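\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{observation}{Observation}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem*{restateMain}{Theorem~\ref{thm:main}}
\newtheorem*{restateCong}{Corollary~\ref{cor:congestion}}

\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\etal}{{\em et al.\ }}

\title{Optimal low-stretch spanning trees for $k$-outerplanar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chekuri et al.\ [SIDMA06] proved that weighted $k$-outerplanar graphs embed into random trees with expected distortion $2^{O(k)}$, and Emek [Algorithmica11] obtained the same bound with spanning trees. The known lower bound is $\Omega(k)$. Recently, Chang, Conroy, Eliot, Le and Vinayak [2026] reduced the upper bound to $O(k^c)$ for a large unspecified constant $c$, using trees that are not subgraphs. For spanning trees the dependence on $k$ has remained exponential.

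We close both gaps: every weighted $k$-outerplanar graph has a random spanning tree with expected stretch $O(k)$, which can be sampled in polynomial time. More generally, fix $\gamma$ faces of an arbitrary planar graph. We construct a random spanning tree in which every pair with an endpoint in the $j$-th layer around these faces has expected stretch $O(j+\log\gamma)$. Both terms are necessary. As a consequence, $k$-outerplanar networks have an $O(k)$-competitive oblivious routing along spanning trees.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents
\newpage

\section{Introduction}\label{sec:intro}

Replacing a graph by a random tree is a standard step in approximation and online algorithms: one solves the problem on the tree, and pays a factor equal to the expected distortion. When the solution has to use the edges of the input network, the tree should be a spanning tree \cite{AKPW95}.

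Let $G=(V,E,w)$ be a connected weighted graph with shortest path metric $d_G$. A random tree $T$ containing $V$ is \emph{dominating} if $d_T(u,v)\ge d_G(u,v)$ always holds. It has \emph{expected stretch} (or distortion) $t$ if
\[
\E\left[d_T(u,v)\right]\le t\cdot d_G(u,v)\qquad\text{for all }u,v\in V .
\]
A spanning tree keeps the weights of $G$, so it is automatically dominating. For $n$-vertex graphs the optimal expected stretch is $\Theta(\log n)$, both for dominating trees \cite{FRT04} and for spanning trees \cite{Haj26}. The lower bound holds already for series-parallel graphs \cite{GNRS04}.

This paper is about a family in which the stretch does not depend on $n$. The first \emph{layer} of a plane graph consists of the vertices on its outer face. The second layer consists of the vertices that are on the outer face once the first layer is deleted, and so on. A graph is \emph{$k$-outerplanar} if it has a drawing with at most $k$ layers. These graphs are the building blocks of Baker's technique \cite{Bak94}.

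Gupta \etal \cite{GNRS04} proved a constant bound for $k=1$. Chekuri \etal \cite{CGNRS06} removed one layer at a time, losing a constant factor at each, and obtained dominating trees with expected stretch $2^{O(k)}$. Emek \cite{Eme11} achieved $2^{O(k)}$ with spanning trees. The first improvement is the very recent work of Chang \etal \cite{CCELV26}, who remove half of the layers at a time and obtain $O(k^c)$. Their exponent $c$ is large and unspecified, and their trees are not spanning. The lower bound is $\Omega(k)$, even for dominating trees \cite{GNRS04,CJLV08}. We show that the lower bound is the truth, and that it is attained by spanning trees.

\begin{theorem}\label{thm:outer}
Every connected weighted $k$-outerplanar graph has a random spanning tree with expected stretch $O(k)$. Given the drawing, the tree can be sampled in polynomial time.
\end{theorem}

Theorem~\ref{thm:outer} is a special case of a statement about all planar graphs. Let $\cF$ be a set of faces of a plane graph. As any face can be made the outer face, we assume that $\cF$ contains it. The first \emph{layer around $\cF$} consists of the vertices on the faces of $\cF$. After $j$ layers are deleted, each face of $\cF$ is contained in a face of the remaining graph, and the vertices on these faces form layer $j+1$. We write $\lambda(v)$ for the index of the layer of $v$.

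\begin{theorem}\label{thm:main}
Let $G=(V,E,w)$ be a connected weighted plane graph, and let $\cF$ be a set of $\gamma$ faces that includes the outer face. One can sample in polynomial time a spanning tree $T$ of $G$ such that for all $u,v\in V$,
\[
\E\left[d_T(u,v)\right]\le O\big(\log\gamma+\min\{\lambda(u),\lambda(v)\}\big)\cdot d_G(u,v) .
\]
\end{theorem}

Taking $\gamma=1$ gives Theorem~\ref{thm:outer}. At the other extreme, suppose that a set of terminals is covered by $\gamma\ge2$ faces. Krauthgamer, Lee and Rika \cite{KLR19} embedded such terminals into dominating trees with expected stretch $O(\log\gamma)$. Theorem~\ref{thm:main} gives this bound with spanning trees, and for every pair that contains at least one terminal. Neither term in the theorem can be improved (Remark~\ref{rem:tight}).

By the duality between distances and capacities \cite{Rac08,AF09}, Theorem~\ref{thm:outer} also has a consequence for routing. Given capacities $c$ and a spanning tree $T$, let $\load_T(f)$ be the capacity of the cut of $G$ defined by the two components of $T-f$ if $f\in T$, and let it be $0$ otherwise.

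\begin{corollary}\label{cor:congestion}
Every connected $k$-outerplanar graph with capacities $c:E\to\mathbb{R}_{>0}$ has a random spanning tree $T$ such that $\E[\load_T(f)]\le O(k)\cdot c(f)$ for every edge $f$. Routing every demand along $T$, averaged over $T$, is an $O(k)$-competitive oblivious routing.
\end{corollary}

\subsection{Technical Ideas}

Our plan comes from Filtser's embedding of planar graphs with a small face cover into $\ell_1$ \cite{Fil20}. There, shortest path separators are removed until the terminals of each remaining cluster lie on one face. The embedding of such a cluster is \emph{truncated}: the norm of a vertex is bounded by its distance to the removed set. This is why the cost of a cluster is added to the cost of the decomposition, and not multiplied by it. The truncation is first achieved for one uniform radius, and then all the scales are combined.

We carry this plan over to spanning trees. In each step we remove a connected subgraph $H$, split the other vertices into connected cells, join each cell to $H$ by a single edge, and recurse on the cells. An edge $e$ at distance $r$ from $H$ is separated with probability $O(w(e)/r)$. Suppose that the final tree is truncated, in the sense that a vertex at distance $r$ from $H$ reaches $H$ by a tree path of expected weight $O(r)$, with a constant that does not depend on the depth of the recursion. Then a separated edge pays $O(r)$, so each step adds $O(1)$ to the stretch.

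In \cite{Fil20} the truncation is enforced by adding a virtual vertex adjacent to all the others. A spanning tree has no such edges. It must reach $H$ through a cell, where distances may be longer by a constant factor, and the same loss recurs inside the cell. This is the source of an exponential bound. We avoid it using two ingredients.

The first is a \emph{skeleton} for the outer face (Section~\ref{sec:construction}). Every plane graph has a subgraph $H$ that contains its outer boundary, preserves up to a constant factor the distances between \emph{all} the vertices of $H$, and has a random spanning tree of constant stretch. We put this tree into the output. Hence pairs on the outer face get an absolute constant stretch, whatever happens in the recursion.

The second is a \emph{truncated partition} (Sections~\ref{sec:uniform} and~\ref{sec:nonuniform}), in which a vertex at distance $r$ from $H$ reaches $H$ by a path of weight $O(r)$ through its own cell.

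Planarity links the two. Every cell is adjacent to $H$, so no cell surrounds another. Thus a path can leave a cell only through the outer face of that cell, and this face is protected by the skeleton of the next step. Now take a shortest path from a vertex $v$ to $H$. Its initial part inside the cell of $v$ is handled by induction, with no loss at all. Only the rest of the path is rerouted, and the detour uses skeletons alone. Consequently the constant does not grow (Claim~\ref{clm:truncated}).

To handle $\gamma$ faces, we add to the skeleton two shortest paths that split these faces in a balanced way, as in \cite{Fil20}. After $O(\log\gamma)$ steps only the outer face is left, and each further step removes a layer.

\subsection{Related Work}\label{sec:related}

The closest work is \cite{CCELV26}. It also clusters the vertices at scales given by their distance to a layer, and recurses on the clusters. Each of its $O(\log k)$ rounds multiplies the distortion by a constant, and the rounds use Steiner point removal, which creates edges that are not in $G$. Attaching the rest of a graph to a subgraph at random goes back to the peeling lemma of Lee and Sidiropoulos \cite{LS09} and the connected $0$-extensions of Englert \etal \cite{EGKRTT14}. Lemma~\ref{lem:nonuniform} is a planar version that also bounds the distances inside the cells.

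Several of our tools are adapted from other settings. The strips and rungs of the skeleton are modeled on the strips and columns of Klein's subset spanner \cite{Kle06}. We need two further properties: a distance guarantee for the added vertices too, and a spanning tree of constant stretch. Deleting a random edge from an ear that is much longer than its base is the method of \cite{GNRS04} for outerplanar graphs. Our uniform partition combines random shifts \cite{MPX13} with the cones of Elkin \etal \cite{EEST08}, and it is analyzed by an excluded minor argument in the spirit of \cite{KPR93,AGGNT19}.

For general graphs, low-stretch spanning trees were introduced by Alon \etal \cite{AKPW95}, and improved in \cite{EEST08,ABN08,AN19} before the optimal bound of Hajiaghayi \cite{Haj26}. The last three works control the radius of the tree by protecting a shortest path in each cluster. Protecting a whole face is our substitute for this idea.

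Lee and Sidiropoulos \cite{LS13} showed that graphs of bounded pathwidth embed into dominating trees with bounded distortion. This does not cover our setting, as outerplanar graphs have unbounded pathwidth. Finally, the original motivation of \cite{CGNRS06} was embedding into $\ell_1$. A recent preprint \cite{Ope26} proves that all planar graphs embed into $\ell_1$ with constant distortion. That result gives no bound for trees, where the $\Omega(k)$ lower bound applies.

\section{Preliminaries}\label{sec:prelim}

\emph{Graphs.} Graphs are finite, simple and undirected, and their edge weights are positive. The weight of a path $P$ is $w(P)$, and $P[x,y]$ is its subpath between $x$ and $y$. We write $G[Z]$ for the subgraph induced by $Z$, and $d_G(v,A)$ for the distance from $v$ to the nearest vertex of $A$. A subgraph of a plane graph inherits its drawing. A vertex is \emph{outer} if it lies on the boundary of the unbounded face.

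\emph{Layers.} To follow $\cF$ through the recursion, we place a \emph{mark} (a point of the plane) inside each bounded face of $\cF$. Let $X$ be an induced subgraph of $G$. A face of $X$ is \emph{special} if it is unbounded or contains a mark, and $L(X)$ is the set of vertices on special faces. Set $\lambda_X(v)=1$ for $v\in L(X)$, and $\lambda_X(v)=1+\lambda_{X-L(X)}(v)$ otherwise. Thus $\lambda_G=\lambda$. Let $\mu(X)$ be the number of marks that lie in bounded faces of $X$.

\begin{observation}\label{obs:layers}
If $X'$ is an induced subgraph of $X$ and $v\in V(X')$, then $\lambda_{X'}(v)\le\lambda_X(v)$. If in addition $X'$ is disjoint from $L(X)$, then $\lambda_{X'}(v)\le\lambda_X(v)-1$.
\end{observation}
\begin{proof}
Each special face of $X$ is contained in a special face of $X'$, so $L(X)\cap V(X')\subseteq L(X')$. Hence $X'-L(X')$ is an induced subgraph of $X-L(X)$, and the first assertion follows by induction on $\lambda_X(v)$. For the second, apply the first to $X'$ and $X-L(X)$.
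\end{proof}

\emph{Separators.} We use the planar separator theorem in the following standard form. It is needed only when $\gamma>1$.

\begin{theorem}[\cite{LT79,Tho04}]\label{thm:separator}
Let $G$ be a connected weighted planar graph with a nonnegative mass on each vertex. One can find in polynomial time two shortest paths $P_1,P_2$ such that every component of $G-(V(P_1)\cup V(P_2))$ has at most $\frac23$ of the total mass.
\end{theorem}

\section{Skeletons}\label{sec:skeletons}

A skeleton is the part of the graph that we remove in one step.

\begin{definition}[Skeleton]\label{def:skeleton}
Let $\kappa,\sigma\ge1$. A connected subgraph $H$ of $G$ is a \emph{$(\kappa,\sigma)$-skeleton} if:
\begin{enumerate}
\item Dilation: $d_H(x,y)\le\kappa\cdot d_G(x,y)$ for all $x,y\in V(H)$.
\item Stretch: $H$ has a random spanning tree $T_H$ with $\E[d_{T_H}(x,y)]\le\sigma\cdot w(xy)$ for every edge $xy$ of $H$.
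\end{enumerate}
\end{definition}

Summing along a shortest path of $H$, we get
\begin{equation}\label{eq:skeleton}
\E[d_{T_H}(x,y)]\le\sigma\cdot d_H(x,y)\le\kappa\sigma\cdot d_G(x,y)\qquad\text{for all }x,y\in V(H).
\end{equation}
Note that $H$ itself is deterministic. We build its tree by adding ears.

\begin{observation}\label{obs:ear}
Let $T_0$ be a random tree on a fixed vertex set. Let $Q$ be a path that meets $T_0$ exactly in its two ends $x,y$, and suppose that $\E[d_{T_0}(x,y)]\le D$. Independently of $T_0$, choose one edge $e$ of $Q$ with probability $w(e)/w(Q)$, and add the other edges of $Q$ to $T_0$. The result is a tree, in which the ends of every edge $e$ of $Q$ are at expected distance at most $\left(2+\frac{D}{w(Q)}\right)w(e)$.
\end{observation}
\begin{proof}
The distance is $w(e)$ if $e$ is not chosen. It is at most $w(Q)+d_{T_0}(x,y)$ if $e$ is chosen.
\end{proof}

Next we show how to tie a shortest path to a subgraph. Let $X$ be a connected graph, $A$ a nonempty subgraph, and $B$ a shortest path in $X$. Write $d=d_X$ and $h(b)=d(b,V(A))$. Scan the vertices of $B$ in nondecreasing order of $h$. Declare $b$ to be a \emph{site} if no earlier site $b'$ has $d(b,b')\le4h(b)$. For each site $b$, fix a shortest path $R_b$ from $b$ to $V(A)$, called its \emph{rung}. Its other end is its \emph{top}. Every vertex of $B$ that belongs to $A$ is a site, and its rung is a single vertex. The \emph{ladder} is the union $J$ of $A$, $B$ and the rungs.

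\begin{lemma}\label{lem:ladder}
The ladder has the following properties.
\begin{enumerate}
\item Distinct sites $b,b'$ satisfy $h(b)+h(b')<\frac12 d(b,b')$.
\item The rungs are pairwise disjoint. The rung $R_b$ meets $B$ only in $b$, and meets $A$ only in its top.
\item Suppose that $\kappa\ge1$ and $d_{A\cup B}(a,a')\le\kappa\cdot d(a,a')$ for all $a,a'\in V(A)$. Then $d_J(x,y)\le11\kappa\cdot d(x,y)$ for all $x,y\in V(J)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the scanning rule, distinct sites satisfy $d(b,b')>4\max\{h(b),h(b')\}$. This gives the first property, and shows that their rungs are disjoint. The rule also gives:
\begin{quote}
$(\ast)$ For every $y\in V(B)$ there is a site $b$, scanned no later than $y$, with $d(y,b)\le4h(y)$. In particular $h(b)\le h(y)$.
\end{quote}

We claim that a rung moves away from $B$ at a linear rate:
\begin{equation}\label{eq:escape}
d(b,z)\le2\,d(z,y)\qquad\text{for every site }b,\ z\in V(R_b),\ y\in V(B).
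\end{equation}
Let $t=d(b,z)$ and $s=d(z,y)$, and suppose that $t>2s$. Then $h(y)\le s+h(b)-t<h(b)$, so $y$ is scanned before $b$. The site $b'$ that $(\ast)$ provides for $y$ is therefore earlier than $b$. But
\[
d(b,b')\le t+s+4\big(s+h(b)-t\big)=4h(b)+5s-3t<4h(b),
\]
so $b$ is not a site. This contradiction proves \eqref{eq:escape}. Taking $y=z$ shows that $R_b$ meets $B$ only in $b$. It meets $A$ only in its top since it is a shortest path to $V(A)$.

For the third property, let $s=d(x,y)$. If $x,y$ both lie on $B$, or on one rung, then $d_J(x,y)=s$. If both lie in $A$, then $d_J(x,y)\le\kappa s$. Up to symmetry, four cases remain.
\begin{itemize}
\item $x\in V(B)$ and $y\in V(A)$. Here $h(x)\le s$. By $(\ast)$ there is a site $b$ with $d(x,b)\le4s$ and $h(b)\le s$. The top of $R_b$ is within distance $6s$ of $y$. Hence $d_J(x,y)\le5s+6\kappa s$.
\item $x\in V(R_b)$ and $y\in V(A)$. The top of $R_b$ is a vertex of $A$ nearest to $x$. So it is within $s$ of $x$ along the rung, and within $2s$ of $y$. Hence $d_J(x,y)\le s+2\kappa s$.
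\item $x\in V(R_b)$ and $y\in V(B)$. By \eqref{eq:escape}, $d(b,x)\le2s$, and so $d(b,y)\le3s$. Hence $d_J(x,y)\le5s$.
\item $x\in V(R_b)$ and $y\in V(R_{b'})$ with $b\ne b'$. By the first property, $s\ge\frac12d(b,b')$ and $d_J(x,y)\le\frac32d(b,b')\le3s$.\qedhere
\end{itemize}
\end{proof}

\begin{lemma}\label{lem:addpath}
Let $H$ be a $(\kappa,\sigma)$-skeleton of a connected graph $G$, and let $B$ be a shortest path in $G$. Then $G$ has an $(11\kappa,4\kappa\sigma)$-skeleton that contains $H$ and $B$.
\end{lemma}
\begin{proof}
Let $J$ be the ladder of $A=H$ and $B$ in $X=G$. Its dilation is at most $11\kappa$ by Lemma~\ref{lem:ladder}.

The union $T_0$ of $T_H$ and the rungs is a tree. The sites divide $B$ into segments between consecutive sites and two (possibly trivial) end pieces. A vertex of $B$ that is not a site does not belong to $T_0$. We add the end pieces in full. A segment that is a single edge of $H$ needs no treatment. Any other segment $Q$, with ends $b,b'$, is added as in Observation~\ref{obs:ear}. We have $w(Q)=d_G(b,b')$. The two rungs have total weight less than $\frac12w(Q)$, so their tops are at distance at most $\frac32w(Q)$. By \eqref{eq:skeleton},
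\[
\E[d_{T_0}(b,b')]\le\left(\tfrac12+\tfrac32\kappa\sigma\right)w(Q).
\]
Thus each edge of $Q$ has expected stretch at most $\frac52+\frac32\kappa\sigma\le4\kappa\sigma$. The edges of $H$ keep their bound $\sigma$, and all other edges of $J$ are in the tree.
\end{proof}

\section{Uniformly Truncated Partition}\label{sec:uniform}

In this section all the vertices are within one distance $\Delta$ of a set of sources that can be drawn on a single face. We partition them into clusters of radius $O(\Delta)$ around sources. It is important that the radius is measured inside the cluster.

\begin{lemma}\label{lem:uniform}
There is an absolute constant $\beta$ with the following property. Let $X$ be a weighted graph, $A\subseteq V(X)$ and $\Delta>0$. Suppose that $d_X(v,A)\le\Delta$ for every vertex $v$, and that $X$ remains planar when a new vertex adjacent to all of $A$ is added. Then there is a random partition of $V(X)$ into clusters such that:
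\begin{enumerate}
\item Truncation: every cluster $C$ has a center $a\in A\cap C$ with $d_{X[C]}(a,v)\le7\Delta$ for all $v\in C$.
\item Lipschitz: the ends of each edge $e$ lie in different clusters with probability at most $\beta\cdot w(e)/\Delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
We treat the components of $X$ separately, so assume that $X$ is connected. Let $h(v)=d_X(v,A)$, and fix a shortest path forest rooted at $A$. The \emph{stem} of $v$ is the path in this forest from $v$ to its root $a_v\in A$. Its weight is $h(v)\le\Delta$.

\paragraph{Construction.}
We work in rounds. Let $R$ be the set of vertices that are not yet clustered, and let $d_R$ denote the distance in $X[R]$. We maintain two invariants:
\begin{itemize}
\item[(a)] the stem of every vertex of $R$ is contained in $R$;
\item[(b)] after the first round, $X-R$ is nonempty and connected.
\end{itemize}
In the first round, let $N$ consist of one arbitrary vertex. In later rounds, let $N$ be the set of vertices of $R$ that have a neighbor outside $R$. Choose a maximal set $Y\subseteq N$ whose pairwise $d_R$-distances exceed $3\Delta$. For each $y\in Y$ independently, sample $\rho_y$ uniformly from $[5\Delta,6\Delta]$. Define on $R$ the functions
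\[
F_y(v)=d_R(a_y,v)-\rho_y\quad(y\in Y),\qquad\qquad F_0(v)=h(v).
\]
Each of them changes by at most $w(e)$ along an edge $e$ of $X[R]$. Every $v\in R$ picks the \emph{option} $o\in Y\cup\{0\}$ that minimizes $F_o(v)$. Ties are broken by a fixed order in which $0$ comes last. The vertices that pick $y$, if there are any, form a cluster with center $a_y$. The vertices that pick $0$ stay in $R$.

Suppose that $v$ picks $y$, and let $z$ lie on a shortest path from $v$ to $a_y$ in $X[R]$. Moving from $v$ to $z$ decreases $F_y$ by $d_R(v,z)$, and decreases no other function by more. So $z$ also picks $y$. Moreover $d_R(a_y,v)\le h(v)+\rho_y\le7\Delta$. This proves the truncation property. The same argument, applied to $F_0$ and the stem of a vertex that picks $0$, proves (a).

If $d_R(v,N)\le\Delta$, then $d_R(v,y)\le4\Delta$ for some $y\in Y$. Hence $d_R(v,a_y)\le5\Delta$ and $F_y(v)\le0\le F_0(v)$. In other words,
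\begin{equation}\label{eq:cover}
\text{every $v\in R$ with $d_R(v,N)\le\Delta$ is clustered in the current round.}
\end{equation}
In particular the process terminates, and the stem of each $y\in Y$ is clustered in the current round. The first round creates one cluster. In a later round, the cluster with center $a_y$ is joined by the stem of $y$ to a vertex that was clustered earlier. This proves (b).

\paragraph{Few centers are close to a vertex.}
We claim that in each round, and for each $u\in R$, at most $31$ vertices $y\in Y$ satisfy $d_R(a_y,u)\le8\Delta$. This is trivial in the first round, so consider a later one.

The stems of distinct vertices of $Y$ are at $d_R$-distance more than $\Delta$. Call distinct $y,y'\in Y$ \emph{adjacent} if $X[R]$ contains a path between their stems with no internal vertex on the stem of any vertex of $Y$. Suppose that some $y$ is adjacent to three vertices $y_1,y_2,y_3$. Consider the following three sets:
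\begin{itemize}
\item the stem of $y$, together with the internal vertices of the three connecting paths;
\item the set $V(X)\setminus R$;
\item the new vertex that is adjacent to all of $A$.
\end{itemize}
They are connected, pairwise disjoint, and disjoint from the stems of $y_1,y_2,y_3$. Each of them has an edge to each of these three stems: the second set to $y_i$, and the third to $a_{y_i}$. This is a $K_{3,3}$ minor, contradicting planarity. So the adjacency graph on $Y$ has maximum degree at most $2$.

If $a_y$ and $a_{y'}$ are both within $8\Delta$ of $u$, then $X[R]$ has a path of weight at most $16\Delta$ between them. Each passage of this path from one stem to a different one has weight more than $\Delta$. Hence $y$ and $y'$ are within $15$ steps in the adjacency graph, and the claim follows.

\paragraph{Separation probability.}
Let $e=uv$ be an edge. We may assume that $w(e)\le\Delta$. If $u$ and $v$ end in different clusters, then in some round both are in $R$ and they pick different options $o,o'$. Condition on the history before a given round. If $u$ or $v$ picks $y\in Y$, then $d_R(a_y,u)\le8\Delta$. So $o$ and $o'$ belong to a set of at most $32$ options that is determined by the history. Furthermore,
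\[
F_o(u)\le F_{o'}(u)\le F_{o'}(v)+w(e)\le F_o(v)+w(e)\le F_o(u)+2w(e).
\]
For a fixed pair of options, at least one has a shift that is uniform in an interval of length $\Delta$ and independent of the other. Thus $|F_o(u)-F_{o'}(u)|\le2w(e)$ has probability at most $4w(e)/\Delta$. We conclude that the round separates $e$ with probability at most $4\binom{32}{2}w(e)/\Delta$. It cannot separate $e$ at all unless $u\in R$ and $d_R(u,N)\le9\Delta$.

It remains to count such rounds. Suppose that $u$ survives one of them, and take a shortest path from $u$ to $N$ in $X[R]$. Let $z$ be the predecessor of the first vertex on this path that is clustered in this round. Then $z$ belongs to the next set $N$, and $d_R(z,N)>\Delta$ by \eqref{eq:cover}. So the value $d_R(u,N)$ drops by more than $\Delta$ from this round to the next. By \eqref{eq:cover} again, there are at most $9$ such rounds. The lemma follows with $\beta=36\binom{32}{2}$.
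\end{proof}

\section{Non-Uniformly Truncated Partition}\label{sec:nonuniform}

We now replace the single radius $\Delta$ by the distance from each vertex to a given connected set.

\begin{lemma}\label{lem:nonuniform}
There is an absolute constant $\beta'$ with the following property. Let $G=(V,E,w)$ be a connected planar graph, let $U\subseteq V$ be a nonempty set that induces a connected subgraph, and write $r(v)=d_G(v,U)$. There is a random partition $\cZ$ of $V\setminus U$ into connected \emph{cells}, where each cell $Z$ has a \emph{portal} edge $x_Z\pi_Z$ with $x_Z\in Z$ and $\pi_Z\in U$, such that:
\begin{enumerate}
\item Truncation: always, $d_{G[Z]}(v,x_Z)+w(x_Z\pi_Z)\le18\,r(v)$ for every cell $Z$ and every $v\in Z$.
\item Lipschitz: for every path $P$ that starts at a vertex $u\notin U$, the probability that $P$ is not contained in one cell is at most $\beta'\cdot w(P)/r(u)$.
\end{enumerate}
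\end{lemma}
\begin{proof}
For each $v\notin U$, let $p(v)$ be the next vertex on a shortest path from $v$ to $U$. Sample $\theta$ uniformly from $[0,1)$, and set $\Delta_i=2^{i+\theta}$ for $i\in\mathbb{Z}$. Define the \emph{slabs} and their sources by
\[
X_i=G\big[\{v:\Delta_i\le r(v)<\Delta_{i+1}\}\big],\qquad A_i=\{v\in V(X_i): r(p(v))<\Delta_i\}.
\]
Following $p$ from a vertex $v$ of $X_i$, we reach $A_i$ inside $X_i$ after weight at most $r(v)-\Delta_i<\Delta_i$. The set $\{v:r(v)<\Delta_i\}$ is connected, and contracting it produces a vertex adjacent to all of $A_i$. So Lemma~\ref{lem:uniform} applies to every nonempty slab, with $\Delta=\Delta_i$.

Attach each resulting cluster, with center $a$, by the edge $a\,p(a)$. This edge leads to a lower slab or to $U$. Hence the clusters form a rooted forest, whose roots are the clusters attached to $U$. A cell is the union of the clusters in one tree of this forest, and its portal is the edge that attaches the root.

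Let $v$ be a vertex of $X_i$. It reaches the center $a$ of its cluster within the cluster by a path of weight at most $7\Delta_i$, and $w(a\,p(a))\le r(a)<2\Delta_i$. Continuing in the same way from $p(a)$, we stay in the cell of $v$ until we cross its portal, and visit each slab at most once. The total weight is at most $\sum_{j\le i}9\Delta_j=18\Delta_i\le18\,r(v)$.

For the second property we may assume that $w(P)<r(u)/2$. Then every vertex $y$ of $P$ has $r(y)>r(u)/2$. An edge $e=yz$ of $P$ has its ends in different slabs with probability at most
\[
|\log_2r(y)-\log_2r(z)|\le3w(e)/r(u).
\]
Condition on a value of $\theta$ for which both ends are in one slab $X_i$. Then $\Delta_i>r(y)/2>r(u)/4$, so the ends lie in different clusters with probability at most $4\beta\cdot w(e)/r(u)$. If neither event occurs for any edge of $P$, then $P$ lies in one cluster. Summing over the edges gives $\beta'=4\beta+3$.
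\end{proof}

\section{Construction of a Skeleton for Planar Graphs}\label{sec:construction}

We begin with a skeleton for the outer face.

\begin{theorem}\label{thm:skeleton}
Every connected weighted plane graph $G$ has a $(44,5)$-skeleton that contains all the vertices and edges on its outer face.
\end{theorem}
\begin{proof}
We use induction on the number of edges. If $G$ has at most two vertices, take $H=G$.

Otherwise, suppose first that the outer face is not bounded by a cycle. Then some outer vertex $z$ is a cut vertex. Write $G=G_1\cup G_2$, where $G_1$ and $G_2$ are connected, have at least one edge each, and share only $z$. An outer vertex or edge of $G$ is outer in each $G_i$ that contains it. So the skeletons $H_1,H_2$ given by induction both contain $z$, and their union contains the outer boundary of $G$. A shortest path of $G$ either stays in one $G_i$, or passes once from one to the other at $z$. Hence $H_1\cup H_2$, with the tree $T_{H_1}\cup T_{H_2}$, is a $(44,5)$-skeleton.

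From now on, the outer face is bounded by a cycle $C$. A \emph{chord} is a path with distinct ends on $C$ that has no other vertex on $C$ and no edge of $C$. A chord $P$ with ends $x,y$ is a \emph{shortcut} if $d_C(x,y)>4w(P)$.

If there is no shortcut, take $H=C$. Any path between vertices of $C$ splits into edges of $C$ and chords, so the dilation is at most $4$. Deleting one edge of $C$, chosen with probability proportional to its weight, gives expected stretch at most $2$.

\paragraph{Cutting off a strip.}
Otherwise, choose a shortcut $B$ whose ends $a,b$ minimize $d_C(a,b)$. Subject to this, let $w(B)$ be minimal. Let $A$ be a shorter arc of $C$ between $a$ and $b$, so that
\begin{equation}\label{eq:long}
w(A)>4w(B).
\end{equation}
The chord $B$ divides the disc bounded by $C$ into two closed discs. Let $X$ (the \emph{strip}) be the subgraph drawn in the disc bounded by $A\cup B$, and let $G'$ be the subgraph drawn in the other one. Both are connected, $G=X\cup G'$, and $X\cap G'=B$. The graph $G'$ has fewer edges than $G$, and $B$ lies on its outer face. Let $H'$ be the skeleton of $G'$ given by induction. It contains $B$ and the other arc of $C$.

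Every subpath of $A$ is a shortest path in $C$, and a proper subpath has weight less than $d_C(a,b)$. By the choice of $B$,
\begin{equation}\label{eq:minimal}
w(A[x,y])\le4w(P)\quad\text{for every chord $P$ with ends $x,y\in V(A)$ and $\{x,y\}\ne\{a,b\}$.}
\end{equation}
A path in $X$ between two vertices of $A$ splits, at the vertices of $A$, into edges of $A$ and chords with both ends on $A$. This has two consequences.

First, $B$ is a shortest path in $X$. Indeed, consider any path from $a$ to $b$ in $X$. If it is a single chord, then it weighs at least $w(B)$ by the choice of $B$. Otherwise it weighs at least $w(A)/4>w(B)$, by \eqref{eq:minimal} and \eqref{eq:long}.

Second, $d_{A\cup B}(x,y)\le4\,d_X(x,y)$ for all $x,y\in V(A)$. To see this, take a shortest path in $X$. Replace a chord with ends $a,b$ by $B$, and any other chord by the subpath of $A$ between its ends.

Let $J$ be the ladder of $A$ and $B$ in $X$. We set $H=H'\cup J$, which is connected and contains $C$.

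\paragraph{Dilation.}
By Lemma~\ref{lem:ladder}, $J$ has dilation at most $44$ in $X$. By induction, $H'$ has dilation at most $44$ in $G'$. Both contain $B$. A shortest path of $G$ between two vertices of $H$ splits, at the vertices of $B$, into paths in $X$ with both ends in $J$ and paths in $G'$ with both ends in $H'$. So $H$ has dilation at most $44$ in $G$.

\paragraph{Stretch.}
The ends of $B$ lie on $A$, so they are sites. Let $a=b_0,b_1,\dots,b_m=b$ be the sites in their order along $B$. Let $a_i$ be the top of the rung of $b_i$, and $h_i$ the weight of this rung. Thus $a_0=a$, $a_m=b$ and $h_0=h_m=0$. Write $s_i=w(B[a,b_i])$ and $t_i=w(A[a,a_i])$.

Let $0<i<m$. By Lemma~\ref{lem:ladder}(2), we have $a_i\notin\{a,b\}$, and the path $B[a,b_i]$ followed by the rung of $b_i$ is a chord. The same holds for $B[b,b_i]$ followed by this rung. Hence \eqref{eq:minimal} gives
\[
t_i\le4(s_i+h_i)\qquad\text{and}\qquad w(A)-t_i\le4\big(w(B)-s_i+h_i\big).
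\]
The first inequality also holds for $i=0$, and the second also holds for $i=m$. Fix $0\le i<m$, and let $D_i=s_{i+1}-s_i$. We use the first inequality for $i$, the second for $i+1$, and then \eqref{eq:long} and Lemma~\ref{lem:ladder}(1):
\[
t_{i+1}-t_i\ \ge\ w(A)-4w(B)+4\big(D_i-h_i-h_{i+1}\big)\ >\ 2D_i .
\]
So the tops appear along $A$ in the order $a_0,\dots,a_m$. They divide $A$ into segments $A_i=A[a_i,a_{i+1}]$ with $w(A_i)>2D_i$.

The union $T_0$ of $T_{H'}$ and the rungs is a tree, and each $A_i$ meets it only in its ends. Since $B\subseteq H'$,
\[
\E[d_{T_0}(a_i,a_{i+1})]\le h_i+h_{i+1}+5D_i\le\tfrac{11}{2}D_i\le\tfrac{11}{4}w(A_i).
\]
Add each $A_i$ as in Observation~\ref{obs:ear}. The result is a spanning tree of $H$. Each edge of $A$ has expected stretch at most $2+\frac{11}{4}<5$. The edges of $H'$ keep their bound $5$, and the edges of the rungs are in the tree.
\end{proof}

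To make progress on the marks as well, we add a separator. As in \cite{Fil20}, each mark is represented by a vertex of its face.

\begin{corollary}\label{cor:skeleton}
There is an absolute constant $\alpha\ge1$ with the following property. Let $G$ be a connected plane graph with marks. For each of the $\mu(G)$ marks $q$ in bounded faces, fix a vertex $v_q$ on the face that contains $q$. Then there are a set $U\subseteq V(G)$ and a random tree $T_U\subseteq G$ with vertex set $U$ such that:
\begin{enumerate}
\item $U$ contains all the outer vertices.
\item $\E[d_{T_U}(x,y)]\le\alpha\cdot d_G(x,y)$ for all $x,y\in U$.
\item Every component of $G-U$ contains $v_q$ for at most $\frac23\mu(G)$ marks $q$.
\end{enumerate}
\end{corollary}
\begin{proof}
Give each vertex $v$ a mass equal to the number of marks $q$ with $v_q=v$, and let $P_1,P_2$ be the paths of Theorem~\ref{thm:separator}. Start from the skeleton of Theorem~\ref{thm:skeleton}, and add $P_1$ and then $P_2$ using Lemma~\ref{lem:addpath}. (If $\mu(G)=0$, skip these two additions.) Let $U$ be the vertex set of the resulting skeleton, and apply \eqref{eq:skeleton}.
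\end{proof}

\section{Spanning Trees Parametrized by Layers and Faces: Proof of Theorem~\ref{thm:main}}\label{sec:main}

Recall the statement.

\begin{restateMain}
Let $G=(V,E,w)$ be a connected weighted plane graph, and let $\cF$ be a set of $\gamma$ faces that includes the outer face. One can sample in polynomial time a spanning tree $T$ of $G$ such that for all $u,v\in V$,
\[
\E\left[d_T(u,v)\right]\le O\big(\log\gamma+\min\{\lambda(u),\lambda(v)\}\big)\cdot d_G(u,v) .
\]
\end{restateMain}

\begin{proof}
The construction is recursive. The marks stay fixed in the plane, and below $G$ denotes the graph of the current call.
\begin{enumerate}
\item Compute the set $U=U(G)$ of Corollary~\ref{cor:skeleton}, and sample the tree $T_U$.
\item Independently, sample the partition $\cZ$ of $V(G)\setminus U$ from Lemma~\ref{lem:nonuniform}.
\item For each cell $Z$, recursively sample a spanning tree $T_Z$ of $G[Z]$, using fresh randomness.
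\item Return the union $T$ of $T_U$, the trees $T_Z$, and the portal edges.
\end{enumerate}
The set $U$ is nonempty, so the recursion terminates. The output is a spanning tree. Write $r(v)=d_G(v,U)$. We first record what planarity says about the cells.

\begin{claim}\label{clm:outside}
Let $Z$ be a cell. Every vertex outside $Z$ lies in the unbounded face of $G[Z]$. Consequently, every vertex of $Z$ that has a neighbor outside $Z$ belongs to $U(G[Z])$.
\end{claim}
\begin{proof}
The graph $G-Z$ is connected, since $G[U]$ is connected and each other cell is connected and adjacent to $U$. So its drawing lies in a single face of $G[Z]$. It contains an outer vertex of $G$, so this face is the unbounded one. The interior of an edge that leaves $Z$ lies in the same face. Hence the end of this edge in $Z$ is an outer vertex of $G[Z]$.
\end{proof}

\paragraph{Truncation.}
The next claim is the heart of the proof. Set $K=37\alpha$.

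\begin{claim}\label{clm:truncated}
For every outcome of $\cZ$, every $y\in U$ and every $v\in V(G)$,
\[
\E[d_T(v,y)\mid\cZ]\le K\cdot d_G(v,y).
\]
\end{claim}
\begin{proof}
We use induction on $|V(G)|$. All the expectations are conditioned on $\cZ$, which does not affect the distribution of $T_U$. If $v\in U$, the claim follows from Corollary~\ref{cor:skeleton}(2).

Otherwise, let $Z$ be the cell of $v$, and let $P$ be a shortest path from $v$ to $y$. Since $y\notin Z$, the path leaves $Z$. Let $z$ be its last vertex before it first does so, and let $t=w(P[z,y])$. Then $r(z)\le t$. By Claim~\ref{clm:outside}, both $z$ and $x_Z$ belong to $U(G[Z])$. We travel from $v$ to $y$ through $z$ and $\pi_Z$.

The path $P[v,z]$ lies in $G[Z]$. By the induction hypothesis for $G[Z]$, averaged over the partition of that call,
\[
\E[d_T(v,z)]\le K\cdot w(P[v,z]).
\]
By Corollary~\ref{cor:skeleton}(2) for $G[Z]$, and then Lemma~\ref{lem:nonuniform}(1),
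\[
\E[d_T(z,\pi_Z)]\le\alpha\cdot d_{G[Z]}(z,x_Z)+w(x_Z\pi_Z)\le18\alpha\,t .
\]
Finally, $d_G(\pi_Z,y)\le d_G(\pi_Z,z)+t\le19t$. By Corollary~\ref{cor:skeleton}(2) for $G$,
\[
\E[d_T(\pi_Z,y)]\le19\alpha\,t .
\]
The sum of the three bounds is $K\cdot w(P[v,z])+37\alpha\,t=K\cdot d_G(v,y)$.
\end{proof}

\paragraph{Progress.}
Let $g(0)=0$, and $g(m)=1+\log_{3/2}m$ for integers $m\ge1$. Define
\[
\Phi(G,u)=g(\mu(G))+\lambda_G(u)\ \ge\ 1 .
\]

\begin{claim}\label{clm:progress}
If $u$ belongs to a cell $Z$, then $\Phi(G[Z],u)\le\Phi(G,u)-1$.
\end{claim}
\begin{proof}
A mark in the unbounded face of $G$ is also in the unbounded face of $G[Z]$. So if $\mu(G)=0$, then $\mu(G[Z])=0$. In this case $L(G)$ is the set of outer vertices, which is disjoint from $Z$. Observation~\ref{obs:layers} gives $\lambda_{G[Z]}(u)\le\lambda_G(u)-1$.

Now let $\mu(G)\ge1$, and consider a mark $q$ in a bounded face $f$ of $G[Z]$. The face of $G$ that contains $q$ is contained in $f$, so $v_q$ lies in the closure of $f$. By Claim~\ref{clm:outside}, $v_q\in Z$. The cell $Z$ is contained in one component of $G-U$, so Corollary~\ref{cor:skeleton}(3) gives $\mu(G[Z])\le\frac23\mu(G)$. Thus $g$ drops by at least $1$, while $\lambda$ does not increase by Observation~\ref{obs:layers}.
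\end{proof}

\paragraph{Stretch.}
Let $K'=K(1+36\beta')$. We prove by induction on $|V(G)|$ that for all $u,v\in V(G)$,
\begin{equation}\label{eq:final}
\E[d_T(u,v)]\le K'\cdot\Phi(G,u)\cdot d_G(u,v).
\end{equation}
If $u\in U$, this follows from Claim~\ref{clm:truncated}. Otherwise, fix a shortest path $P$ from $u$ to $v$. Condition on $\cZ$, and let $Z$ be the cell of $u$.

If $P$ is contained in $Z$, then $d_{G[Z]}(u,v)=d_G(u,v)$. By the induction hypothesis and Claim~\ref{clm:progress},
\[
\E[d_T(u,v)\mid\cZ]\le K'\big(\Phi(G,u)-1\big)\cdot d_G(u,v).
\]
If $P$ is not contained in $Z$, we travel through $\pi_Z\in U$. Since $d_G(u,\pi_Z)\le18\,r(u)$, two applications of Claim~\ref{clm:truncated} give
\[
\E[d_T(u,v)\mid\cZ]\le K\big(d_G(u,\pi_Z)+d_G(\pi_Z,v)\big)\le K\big(36\,r(u)+d_G(u,v)\big).
\]
By Lemma~\ref{lem:nonuniform}(2), the second case has probability at most $\beta'\cdot d_G(u,v)/r(u)$. Altogether,
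\[
\E[d_T(u,v)]\le\Big(K'\big(\Phi(G,u)-1\big)+K+36K\beta'\Big)\cdot d_G(u,v),
\]
which is \eqref{eq:final}. In the input graph $\mu(G)=\gamma-1$, so $\Phi(G,u)=O(\log\gamma+\lambda(u))$. The distribution of $T$ does not depend on the pair, so we may take $u$ to be the endpoint in the lower layer.

\paragraph{Polynomial Implementation.}
As usual, we assume that a uniform real number can be sampled in one step. The sets $U$ of different calls are disjoint and nonempty, so there are at most $n$ calls. The induction in Theorem~\ref{thm:skeleton} has $O(n)$ steps. In each, the shortcut $B$ is found by computing a lightest chord for every pair of vertices on $C$. Ladders also require only shortest path computations. Lemma~\ref{lem:nonuniform} has at most $n$ nonempty slabs, and every round of Lemma~\ref{lem:uniform} clusters at least one vertex.
\end{proof}

\begin{remark}[Tightness]\label{rem:tight}
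The $k$-th diamond graph is obtained from a single edge by $k$ rounds of replacing each edge with two parallel paths of two edges. Draw the two paths side by side along the replaced edge. Then every new vertex shares a face with a vertex of an earlier round, so the graph is $(k+1)$-outerplanar. Every distribution over dominating trees for it has expected stretch $\Omega(k)$ \cite{GNRS04}. For the other term, let $\cF$ be the set of all faces of a square grid, so that $\lambda\equiv1$. Every distribution over spanning trees of the grid has expected stretch $\Omega(\log\gamma)$ \cite{AKPW95}.
\end{remark}

\section{Oblivious Routing (and proof of Corollary~\ref{cor:congestion})}\label{sec:routing}

The passage from stretch to congestion is due to R\"acke \cite{Rac08} and to Andersen and Feige \cite{AF09}. We include the short argument.

\begin{restateCong}
Every connected $k$-outerplanar graph with capacities $c:E\to\mathbb{R}_{>0}$ has a random spanning tree $T$ such that $\E[\load_T(f)]\le O(k)\cdot c(f)$ for every edge $f$. Routing every demand along $T$, averaged over $T$, is an $O(k)$-competitive oblivious routing.
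\end{restateCong}
\begin{proof}
Let $t=O(k)$ be the bound of Theorem~\ref{thm:outer}. By the minimax theorem, it is enough to find, for every probability vector $p$ on $E$, a spanning tree with $\sum_fp(f)\,\load_T(f)/c(f)\le t$. By continuity we may assume that $p$ is positive. Apply Theorem~\ref{thm:outer} with the weights $w(f)=p(f)/c(f)$. An edge $uv$ crosses the cut of a tree edge $f$ exactly when $f$ is on the tree path from $u$ to $v$. Therefore
\[
\E\Big[\sum_{f\in E}\frac{p(f)}{c(f)}\,\load_T(f)\Big]=\E\Big[\sum_{uv\in E}c(uv)\,d_T(u,v)\Big]\le t\sum_{e\in E}c(e)\,w(e)=t,
\]
and some tree meets the bound.

Now consider demands that can be routed in $G$ with congestion $1$. The total demand across the cut of a tree edge $f$ is at most $\load_T(f)$. So routing along $T$ places at most $\load_T(f)$ units on $f$, and the average over $T$ is at most $t\cdot c(f)$.
\end{proof}

{\small
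\begin{thebibliography}{EGKRTT14}

\bibitem[ABN08]{ABN08}
I.~Abraham, Y.~Bartal, and O.~Neiman.
Nearly tight low stretch spanning trees.
In \emph{FOCS}, 2008.

\bibitem[AF09]{AF09}
R.~Andersen and U.~Feige.
Interchanging distance and capacity in probabilistic mappings.
arXiv:0907.3631, 2009.

\bibitem[AGGNT19]{AGGNT19}
I.~Abraham, C.~Gavoille, A.~Gupta, O.~Neiman, and K.~Talwar.
Cops, robbers, and threatening skeletons: Padded decomposition for minor-free graphs.
\emph{SIAM J. Comput.}, 48(3):1120--1145, 2019.

\bibitem[AKPW95]{AKPW95}
N.~Alon, R.~M. Karp, D.~Peleg, and D.~West.
A graph-theoretic game and its application to the $k$-server problem.
\emph{SIAM J. Comput.}, 24(1):78--100, 1995.

\bibitem[AN19]{AN19}
I.~Abraham and O.~Neiman.
Using petal-decompositions to build a low stretch spanning tree.
\emph{SIAM J. Comput.}, 48(2):227--248, 2019.

\bibitem[Bak94]{Bak94}
B.~S. Baker.
Approximation algorithms for NP-complete problems on planar graphs.
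\emph{J. ACM}, 41(1):153--180, 1994.

\bibitem[CCELV26]{CCELV26}
H.-C. Chang, J.~Conroy, W.~Eliot, H.~Le, and Vinayak.
Peeling half the onion: Embedding $k$-outerplanar graphs into $\ell_1$ and trees with a polynomial distortion (in $k$).
arXiv:2610.10888, 2026.

\bibitem[CGNRS06]{CGNRS06}
C.~Chekuri, A.~Gupta, I.~Newman, Y.~Rabinovich, and A.~Sinclair.
Embedding $k$-outerplanar graphs into $\ell_1$.
\emph{SIAM J. Discrete Math.}, 20(1):119--136, 2006.

\bibitem[CJLV08]{CJLV08}
A.~Chakrabarti, A.~Jaffe, J.~R. Lee, and J.~Vincent.
Embeddings of topological graphs: Lossy invariants, linearization, and 2-sums.
In \emph{FOCS}, pages 761--770, 2008.

\bibitem[EEST08]{EEST08}
M.~Elkin, Y.~Emek, D.~A. Spielman, and S.-H. Teng.
Lower-stretch spanning trees.
\emph{SIAM J. Comput.}, 38(2):608--628, 2008.

\bibitem[EGKRTT14]{EGKRTT14}
M.~Englert, A.~Gupta, R.~Krauthgamer, H.~R\"acke, I.~Talgam-Cohen, and K.~Talwar.
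Vertex sparsifiers: New results from old techniques.
\emph{SIAM J. Comput.}, 43(4):1239--1262, 2014.

\bibitem[Eme11]{Eme11}
Y.~Emek.
$k$-outerplanar graphs, planar duality, and low stretch spanning trees.
\emph{Algorithmica}, 61(1):141--160, 2011.

\bibitem[Fil20]{Fil20}
A.~Filtser.
A face cover perspective to $\ell_1$ embeddings of planar graphs.
In \emph{SODA}, pages 1945--1954, 2020. Full version: arXiv:1903.02758.

\bibitem[FRT04]{FRT04}
J.~Fakcharoenphol, S.~Rao, and K.~Talwar.
A tight bound on approximating arbitrary metrics by tree metrics.
\emph{J. Comput. Syst. Sci.}, 69(3):485--497, 2004.

\bibitem[GNRS04]{GNRS04}
A.~Gupta, I.~Newman, Y.~Rabinovich, and A.~Sinclair.
Cuts, trees and $\ell_1$-embeddings of graphs.
\emph{Combinatorica}, 24(2):233--269, 2004.

\bibitem[Haj26]{Haj26}
M.~Hajiaghayi.
Logarithmic embeddings into probabilistic spanning trees for distances and capacities.
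arXiv:2611.05189, 2026.

\bibitem[Kle06]{Kle06}
P.~N. Klein.
A subset spanner for planar graphs, with application to subset TSP.
In \emph{STOC}, 2006.

\bibitem[KLR19]{KLR19}
R.~Krauthgamer, J.~R. Lee, and H.~Rika.
Flow-cut gaps and face covers in planar graphs.
In \emph{SODA}, pages 525--534, 2019.

\bibitem[KPR93]{KPR93}
P.~Klein, S.~A. Plotkin, and S.~Rao.
Excluded minors, network decomposition, and multicommodity flow.
In \emph{STOC}, pages 682--690, 1993.

\bibitem[LS09]{LS09}
J.~R. Lee and A.~Sidiropoulos.
On the geometry of graphs with a forbidden minor.
In \emph{STOC}, pages 245--254, 2009.

\bibitem[LS13]{LS13}
J.~R. Lee and A.~Sidiropoulos.
Pathwidth, trees, and random embeddings.
\emph{Combinatorica}, 33(3):349--374, 2013.

\bibitem[LT79]{LT79}
R.~J. Lipton and R.~E. Tarjan.
A separator theorem for planar graphs.
\emph{SIAM J. Appl. Math.}, 36(2):177--189, 1979.

\bibitem[MPX13]{MPX13}
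G.~L. Miller, R.~Peng, and S.~C. Xu.
Parallel graph decompositions using random shifts.
In \emph{SPAA}, 2013.

\bibitem[Ope26]{Ope26}
OpenAI.
Planar graph metrics embed into $L_1$ with constant distortion.
Preprint, \url{https://github.com/openai/math}, September 2026.

\bibitem[R\"ac08]{Rac08}
H.~R\"acke.
Optimal hierarchical decompositions for congestion minimization in networks.
In \emph{STOC}, 2008.

\bibitem[Tho04]{Tho04}
M.~Thorup.
Compact oracles for reachability and approximate distances in planar digraphs.
\emph{J. ACM}, 51(6):993--1024, 2004.

\end{thebibliography}
}

\end{document}
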